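\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\newtheorem{example}{Example}[section]

\newcommand\bR{\mathbb{R}}
\newcommand\bS{\mathbb{S}}
\newcommand\cP{\mathcal{P}}
\newcommand{\sign}{\operatorname{sign}}
\newcommand{\osc}{\operatornamewithlimits{osc}}

\begin{document}

\title[Harnack's inequality with drift in $L_{d+1}$]
{On Harnack's inequality for diffusion processes with drift in $L_{d+1}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the parabolic Harnack inequality for uniformly nondegenerate diffusion processes and nondivergence equations with Borel coefficients and a drift of any size in $L_{d+1}$ or, more generally, in $L_{p,q}$ with $d/p+1/q=1$, $p,q<\infty$. This confirms a conjecture of N.V. Krylov. The exponent $d+1$ cannot be lowered, and the caloric functions need not be continuous.
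\end{abstract}

\maketitle

\section{Introduction}

Let $d\geq2$, $\delta\in(0,1]$, and let $\bS_{\delta}$ consist of the symmetric $d\times d$ matrices with spectrum in $[\delta,\delta^{-1}]$. Take Borel functions $a:\bR^{d+1}\to\bS_{\delta}$ and $b:\bR^{d+1}\to\bR^{d}$ of $(t,x)$ and set
$$
Lu=\partial_{t}u+a^{ij}D_{ij}u+b^{i}D_{i}u .
$$
We study nonnegative solutions of $Lu=0$ and, more generally, nonnegative caloric functions of the corresponding diffusion processes. Our only assumption on the drift is that $b\in L_{p,q}$, where
\begin{equation}\label{line}
p,q\in(1,\infty),\qquad \frac dp+\frac1q=1 .
\end{equation}
Here $p$ refers to $x$ and $q$ to $t$, see \eqref{norm}. The model case is $p=q=d+1$.

For bounded $b$, Harnack's inequality is due to Krylov and Safonov \cite{KS}, and its proof starts from the parabolic Aleksandrov estimate. That estimate was extended to $b\in L_{d+1}$ by Nazarov and Ural'tseva \cite{NU} and to the range \eqref{line} by Nazarov \cite{Na}. In the elliptic case, Safonov \cite{Sa} showed that Harnack's inequality holds under the same condition $b\in L_{d}$ as the Aleksandrov estimate.

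There is an obstacle to a parabolic version of Safonov's theorem. The elliptic condition $b\in L_{d}$ is invariant under dilations, but under \eqref{line} the rescaled drift $b_{r}(t,x)=rb(r^{2}t,rx)$ satisfies
\begin{equation}\label{scaling}
\|b_{r}\|^{q}_{L_{p,q}}=r^{-1}\|b\|^{q}_{L_{p,q}} .
\end{equation}
Thus the drift is supercritical and may overwhelm the diffusion on small scales. In the scale of the spaces $L_{p}(\bR^{d+1})$ the critical exponent is $d+2$.

The known Harnack inequalities for $L$ require a scale invariant bound on $b$ on all small scales. G. Chen \cite{Ch1,Ch2} considered critical Lebesgue and Morrey spaces. Krylov treated Morrey classes in \cite{Kr21} and in the recent book \cite{Kr26}. Supercritical drifts have been allowed when they are divergence free and the principal part is in divergence form, see \cite{IKR,AD}. The methods used there rest on integration by parts.

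In \cite{Kr20} Krylov constructed strong Markov diffusion processes with any drift in $L_{p,q}$. In Section 4 of \cite{Kr21} he conjectured that Harnack's inequality holds for them without further assumptions, and he left open whether their caloric functions are H\"older continuous. We prove the conjecture in the whole range \eqref{line} (Theorem \ref{main}) and answer the second question in the negative (Example \ref{ex2}). For $p\geq q$ the range is optimal (Example \ref{ex1}). To the best of our knowledge, Theorem \ref{main} is new even when $a$ is the unit matrix.

The proof is built on the idea of Krylov's paper \cite{Kr23}. There the drift is measured by the expectation of $\int|b|\,dt$ along the path, and it is called moderated if this quantity is small compared with the scale. The same quantity enters the Aleksandrov estimate with a power less than one, so it can be estimated in terms of itself. Our drift is not moderated. We show in Section \ref{sec4} that, for the purpose of estimating potentials from below, it can be exchanged for one that is moderated on a single given scale. In Section \ref{sec5} we deduce a Gaussian estimate of exit times. In Section \ref{sec6} we combine these facts in a domain whose lateral boundary moves outward as the norm of $b$ is used up.

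We write $B_{r}(x)$ for the open ball with center $x$ and radius $r$, $B_{r}=B_{r}(0)$, $|\Gamma|$ for Lebesgue measure, and $e_{1}$ for the first basis vector. The letter $N$ stands for finite constants and $c$ for constants in $(0,1)$. They may change from line to line and may always depend on $d,\delta,p$. Other dependence is indicated in the statements.

\section{Main results}

For $p,q\in[1,\infty)$ we order the integrations as in \cite{Na,Kr20,Kr23}:
\begin{equation}\label{norm}
\|f\|=\|f\|_{L_{p,q}}=
\begin{cases}
\Big(\int_{\bR}\big(\int_{\bR^{d}}|f|^{p}\,dx\big)^{q/p}dt\Big)^{1/q}&\text{if }p\geq q,\\[2mm]
\Big(\int_{\bR^{d}}\big(\int_{\bR}|f|^{q}\,dt\big)^{p/q}dx\Big)^{1/p}&\text{if }p\leq q.
\end{cases}
\end{equation}
The space $W^{1,2}_{p,q}(C)$ consists of $u$ such that $u,Du,D^{2}u,\partial_{t}u$ are in $L_{p,q}(C)$, and $W^{1,2}_{p}=W^{1,2}_{p,p}$. Unless stated otherwise, \eqref{line} holds and $\|b\|<\infty$.

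By a {\em diffusion process corresponding to\/} $a,b$ we mean a Borel family of probability measures $P_{t,x}$ on the space of continuous paths $x_{s}$, $s\geq0$, such that $(t+s,x_{s})$ is strong Markov and under $P_{t,x}$
$$
x_{s}=x+\int_{0}^{s}\sqrt{2a}\,(t+r,x_{r})\,dw_{r}+\int_{0}^{s}b(t+r,x_{r})\,dr
$$
with a Wiener process $w$. Such a family exists by \cite{Kr20}. It need not be unique, and we fix any one.

For a cylinder $C=[t_{1},t_{2})\times B_{r}(y)$, let $\tau_{C}$ be the first exit time of $(t+s,x_{s})$ from $C$. A Borel function $u$ on $\bar C$, bounded or nonnegative, is {\em caloric in\/} $C$ if for all $(t,x)\in C$
\begin{equation}\label{caloric}
u(t,x)=E_{t,x}u(t+\gamma,x_{\gamma})
\end{equation}
with $\gamma=\tau_{C}$. The strong Markov property then gives \eqref{caloric} for all stopping times $\gamma\leq\tau_{C}$.

\begin{theorem}\label{main}
Let $R>0$, $K\geq1$, $C=[0,2R^{2})\times B_{2R}$, and suppose that $\|bI_{C}\|^{q}\leq KR$. Then for any nonnegative $u$ caloric in $C$ and any $x,y\in\bar B_{R}$
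\begin{equation}\label{harnack}
u(R^{2},y)\leq Nu(0,x),
\end{equation}
where $N=N(d,\delta,p,K)$.
\end{theorem}

The hypothesis involves only one cylinder, and $K$ is arbitrary. Hence the theorem applies to every $b\in L_{p,q}$ and every $R$. Its analytic form is the following.

\begin{theorem}\label{pde}
Let $R,K,C,b$ be as in Theorem \ref{main}. Let $u\in W^{1,2}_{p,q}(C)$ be nonnegative and continuous in $\bar C$, and let $f:=Lu\in L_{p,q}(C)$. Then for $x,y\in\bar B_{R}$
$$
u(R^{2},y)\leq N\big(u(0,x)+R^{d/p}\|fI_{C}\|\big),\qquad N=N(d,\delta,p,K).
$$
\end{theorem}

Both theorems are proved in Section \ref{sec6}. Call $u$ caloric in an open set if it is caloric in each cylinder whose closure lies in this set. Put $Q_{r}(z)=z+(-r^{2},r^{2})\times B_{r}$.

\begin{corollary}\label{cont}
(i) A bounded function caloric in an open set is continuous at each point $z$ of this set at which
\begin{equation}\label{point}
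\liminf_{r\downarrow0}r^{-1}\|bI_{Q_{r}(z)}\|^{q}<\infty .
\end{equation}
If $b\in L_{d+1}$, this excludes only a set of zero one-dimensional parabolic Hausdorff measure.

(ii) A bounded function caloric in $\bR^{d+1}$ is constant.
\end{corollary}

Indeed, let $z=0$ and $\|bI_{Q_{2r}(0)}\|^{q}\leq Kr$. For $(t,x)\in Q_{r/2}(0)$ apply Theorem \ref{main}, shifted in time and with $R^{2}=r^{2}/2-t$, to $u-\inf u$ and $\sup u-u$, the extrema being taken over $Q_{2r}(0)$. This compares their values at $(t,x)$ with those at $(r^{2}/2,0)$ and yields
$$
\osc_{Q_{r/2}(0)}u\leq(1-c(K))\osc_{Q_{2r}(0)}u .
$$
Using this along a sequence $r\to0$ or $r\to\infty$, we get the continuity and (ii). If $p=q=d+1$, then by Vitali's covering lemma the set where \eqref{point} fails has one-dimensional parabolic measure at most $N\|b\|^{d+1}/K$ for every $K$.

\begin{remark}
The case $d/p+1/q<1$ reduces to \eqref{line} by H\"older's inequality. At the endpoint $(p,q)=(\infty,1)$ Theorem \ref{main} is false. To see this, take $R=1$, $b=5\varepsilon^{-1}e_{1}I_{1/2<t<1/2+\varepsilon}$, and let $u$ be the probability of leaving $C$ through its top. Then $u(0,0)\to0$ as $\varepsilon\downarrow0$, while $u(1,0)$ stays away from zero. The other endpoint $(d,\infty)$ is scale invariant and is not considered here.
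\end{remark}

In the next two examples $a$ is the unit matrix. The first one uses a rapidly moving trap. Moving concentrated drifts were used for a similar purpose in \cite{AD}.

\begin{example}\label{ex1}
Let $1\leq q\leq p<\infty$ and $d/p+1/q>1$, for instance $p=q<d+1$. We show that \eqref{harnack} fails even for drifts of arbitrarily small norm. Take $R=1$ and for small $\varepsilon>0$ set
$$
\Lambda=\varepsilon^{-2}\ln^{2}\varepsilon,\quad \ell_{t}=3\varepsilon^{-1}(t-1)e_{1},\quad
U=\{1\leq t\leq1+\varepsilon,\ |x-\ell_{t}|\leq\varepsilon\},
$$
$$
b(t,x)=\big(3\varepsilon^{-1}e_{1}-\Lambda(x-\ell_{t})\big)I_{U}(t,x).
$$
Then $\|b\|\leq N\varepsilon^{d/p+1/q-1}\ln^{2}\varepsilon\to0$. Let $\zeta$ be smooth and $I_{U}\leq\zeta\leq I_{U'}$, where $U'$ is the $\varepsilon$-neighborhood of $U$. Put $u(t,x)=E_{t,x}\zeta(t+\tau_{C},x_{\tau_{C}})$. This function is caloric and, since $b$ is bounded, it is also a Sobolev solution of $Lu=0$.

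Under $P_{0,0}$ there is no drift before $U'$ is reached. To reach $U'$, the path must come within $2\varepsilon$ of the $x^{1}$-axis at a time in $[1-\varepsilon,1+2\varepsilon]$. Hence $u(0,0)\to0$.

Under $P_{1,0}$ the process $y_{s}=x_{s}-\ell_{1+s}$ satisfies $dy_{s}=\sqrt2\,dw_{s}-\Lambda y_{s}\,ds$ until the exit from $U$. For $F(y)=\exp(\Lambda|y|^{2}/4)$ we have
$$
\Delta F-\Lambda y^{i}D_{i}F=\Lambda(d/2-\Lambda|y|^{2}/4)F\leq N\Lambda .
$$
By It\^o's formula, $|y_{s}|$ reaches $\varepsilon$ before time $\varepsilon$ with probability at most $(1+N\Lambda\varepsilon)e^{-\Lambda\varepsilon^{2}/4}\to0$. Otherwise the process leaves $C$ at a point of $U$. Therefore $u(1,0)\to1$.

For $q>p$ the same example works if $(d-1)/p+2/q>1$. We do not claim that \eqref{line} is optimal when $q>p$.
\end{example}

\begin{example}\label{ex2}
Drifts of the following type are familiar from examples of nonuniqueness. Under \eqref{line} take $\alpha\in(d/(d+p),1/2)$ and set
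$$
b(t,x)=\alpha t^{\alpha-1}(\sign x^{1})\,e_{1}I_{0<t<1,\ |x|<2t^{\alpha}} .
$$
The part of $b$ in $2^{-k-1}\leq t<2^{-k}$ has norm at most $N2^{-k(\alpha(d+p)-d)/p}$, so that $b\in L_{p,q}$. The function $u(t,x)=E_{t,x}\sign x^{1}_{1-t}$ is bounded and caloric in $\{t<1\}$. For $t>0$ the measure $P_{t,x}$ is unique, and hence $u$ is odd in $x^{1}$. It follows that for $t,x^{1}>0$ the value $u(t,x)$ is the probability that $x^{1}_{s}$ does not vanish on $[0,1-t]$.

Since $\alpha<1/2$, the event $\{\sqrt2|w_{s}|<s^{\alpha}\text{ for all }s\in(0,1]\}$ has probability $\pi_{0}>0$. On this event the path issued from $(\varepsilon,\varepsilon^{\alpha}e_{1})$ is $(\varepsilon+s)^{\alpha}e_{1}+\sqrt2w_{s}$, and its first coordinate stays positive. Thus $\pm u(\varepsilon,\pm\varepsilon^{\alpha}e_{1})\geq\pi_{0}$ for all $\varepsilon\in(0,1)$, and $u$ is discontinuous at the origin.
\end{example}

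\section{Preliminary results}

Let $m$ be the least integer not smaller than $\max(p,q)$. Minkowski's inequality is reversed for exponents in $(0,1]$. Applying it to the outer integral in \eqref{norm}, we see that $\|fI_{A}\|^{\max(p,q)}$ is a superadditive function of the set $A$. Therefore, for disjoint Borel $A_{j}\subset\bR^{d+1}$,
\begin{equation}\label{super}
\sum_{j}\|fI_{A_{j}}\|^{m}\leq\|f\|^{m}.
\end{equation}
Also, for $0\leq s\leq t$, with the indicators referring to the time variable,
\begin{equation}\label{supertime}
\|fI_{[s,t]}\|^{q}\leq\|fI_{[0,t]}\|^{q}-\|fI_{[0,s]}\|^{q}.
\end{equation}
For $q\geq p$ this is the superadditivity just mentioned, and for $p\geq q$ it is an equality. The function $\|fI_{[0,t]}\|$ is continuous in $t$ if $\|f\|<\infty$.

By an {\em It\^o process\/} we mean a process
$$
x_{t}=x_{0}+\int_{0}^{t}\sigma_{s}\,dw_{s}+\int_{0}^{t}b_{s}\,ds
$$
on some filtered probability space, with nonrandom $x_{0}$, progressively measurable coefficients, locally integrable $b_{t}$, and $a_{t}=(1/2)\sigma_{t}\sigma_{t}^{*}\in\bS_{\delta}$. Then $r^{-1}x_{r^{2}t}$ is an It\^o process too. Together with \eqref{scaling} this is what we mean by scaling.

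The following form of the Aleksandrov estimate is due to Krylov. See Theorem 3.1 of \cite{Kr23} for $p=q=d+1$, and \cite{Kr20} or Section 1.1 of \cite{Kr26} for the general case.

\begin{theorem}\label{alek}
For any It\^o process, bounded stopping time $\tau$, and Borel $f\geq0$
\begin{equation}\label{alekest}
E\int_{0}^{\tau}f(t,x_{t})\,dt\leq N(d,\delta)\big(E\tau+\bar b^{2}\big)^{d/(2p)}\|f\|,
\qquad \bar b:=E\int_{0}^{\tau}|b_{t}|\,dt .
\end{equation}
\end{theorem}

In the rest of this section and in Theorem \ref{occup} we fix $K\geq1$ and a nonrandom Lipschitz curve $\ell_{t}$ in $\bR^{d}$ with $\int_{0}^{K}|\dot\ell_{t}|\,dt\leq K$. The next argument is that of Lemma 2.1 of \cite{Kr23}.

\begin{lemma}\label{boot}
Let $x_{t}$ be an It\^o process and $\tau\leq K$ a stopping time. Suppose that $|b_{t}|\leq h(t,x_{t}+\ell_{t})$ for $t<\tau$, where $h\geq0$ is Borel and $\|h\|\leq K$. Then $\bar b\leq N$ and for Borel $f\geq0$
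$$
E\int_{0}^{\tau}f(t,x_{t}+\ell_{t})\,dt\leq N\|f\|,\qquad
E\int_{0}^{\tau}f(t,x_{t})\,dt\leq N\min\big(\|f\|,\|f\|_{L_{d+1}}\big),
$$
where $N=N(K)$.
\end{lemma}

Proof. By stopping when $\int_{0}^{t}|b_{s}|\,ds$ reaches a large level, we may suppose that $\bar b<\infty$. Theorem \ref{alek}, applied to $x_{t}+\ell_{t}$ and $h$, gives $\bar b\leq N(K)(1+\bar b)^{d/p}$. Since $d/p<1$, we get $\bar b\leq N(K)$. The other estimates follow from Theorem \ref{alek}, used with $(p,q)$ and with $(d+1,d+1)$. \qed

\medskip
Set
$$
Q=[0,K)\times B_{2},\quad Q'=[0,K)\times B_{1},\quad \cP(v)=\inf_{a\in\bS_{\delta}}a^{ij}D_{ij}v .
$$
Note that $\cP(v)=a^{ij}D_{ij}v$ for a Borel $\bS_{\delta}$-valued function $a$ depending on $v$. We need three known facts, all of which concern bounded drifts.

(a) It\^o equations with bounded Borel coefficients and uniformly nondegenerate diffusion have weak solutions. For It\^o processes with bounded drift, It\^o's formula holds for functions in $W^{1,2}_{d+3}(Q)$ up to the exit from $Q$. See Sections 2.6 and 2.10 of \cite{Kr77}.

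(b) Let $H(t,x,z)$ be the infimum of a family of affine functions of $z\in\bR^{d}$ whose coefficients are uniformly bounded and continuous in $(t,x)$. Then the Bellman equation $\partial_{t}v+\cP(v)+H(t,x,Dv)=0$ has a solution $v\in W^{1,2}_{d+3}(Q)$ vanishing on $\bar Q\setminus Q$. Its norm is estimated in terms of $d,\delta,K$ and the bounds of the coefficients. See \cite{DKL}. By embedding theorems the same is true of $\sup|Dv|$.

(c) Let $\psi\in W^{1,2}_{d+3}(Q)$ be nonnegative and satisfy $\partial_{t}\psi+a^{ij}D_{ij}\psi=-f$, where $a$ is Borel and $\bS_{\delta}$-valued, $0\leq f\leq1$, and $\int_{Q'}f\,dxdt\geq\xi>0$. Then $\psi(0,x)\geq c(d,\delta,K,\xi)>0$ for $|x|\leq1$. This is the Krylov--Safonov estimate of the time spent in a set of positive measure, see \cite{KS}, \cite{Kr12}, or Chapter 2 of \cite{Kr26}.

They imply that a process can avoid a set of positive measure only if its drift fails to be moderated on the scale of $Q$.

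\begin{lemma}\label{moder}
Let $f$ be continuous, $0\leq f\leq1$, and $\int_{Q'}f\,dxdt\geq\xi>0$. Let $x_{t}$ be an It\^o process with bounded drift and $|x_{0}|\leq1$, and let $\tau$ be the first exit time of $(t,x_{t})$ from $Q$. Then
$$
E\int_{0}^{\tau}\big(f(t,x_{t})+|b_{t}|\big)\,dt\geq c(K,\xi).
$$
\end{lemma}

Proof. Let $\psi$ be the solution from (b) with $H=f$. It is nonnegative by the maximum principle, $|D\psi|\leq N(K)$, and $\psi(0,x_{0})\geq c$ by (c). Since $\partial_{t}\psi+a^{ij}_{t}D_{ij}\psi\geq-f$, It\^o's formula gives
$$
\psi(0,x_{0})\leq E\int_{0}^{\tau}\big(f(t,x_{t})+N|b_{t}|\big)\,dt .\qed
$$

\section{Moderating the drift}\label{sec4}

The main point of the next theorem is that $K$ is arbitrary and nothing is assumed on smaller scales.

\begin{theorem}\label{occup}
Let $x_{t}$ be an It\^o process with $|x_{0}|\leq1$ and let $\tau$ be the first exit time of $(t,x_{t})$ from $[0,K)\times B_{3}$. Suppose that $|b_{t}|\leq h(t,x_{t}+\ell_{t})$ for $t<\tau$, where $h\geq0$ is Borel and $\|h\|\leq K$. Then for any Borel $\Gamma\subset Q'$ with $|\Gamma|\geq\xi>0$
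\begin{equation}\label{occupest}
E\int_{0}^{\tau}I_{\Gamma}(t,x_{t})\,dt\geq c(K,\xi).
\end{equation}
\end{theorem}

In the proof we sort points by the order of magnitude of a gradient. This is related to Aleksandrov's use of a weight in the space of gradients, see Section 9.1 of \cite{GT}.

\medskip
Proof. Take continuous compactly supported $g\geq0$ and $0\leq f\leq1$ such that $\|g\|\leq2K$ and $\int_{Q'}f\,dxdt\geq\xi/2$. Set $\tilde g(t,x)=g(t,x+\ell_{t})$. For $M\geq1$, fact (b) provides $v\in W^{1,2}_{d+3}(Q)$, vanishing on $\bar Q\setminus Q$, such that
\begin{equation}\label{bellman}
\partial_{t}v+\cP(v)-\tilde g|Dv|-M(|Dv|-1)_{+}+f=0 .
\end{equation}

{\em Step 1. We claim that\/}
\begin{equation}\label{vlow}
v(0,x_{0})\geq c_{0}=c_{0}(K,\xi)>0,
\end{equation}
{\em with $c_{0}$ independent of $M,g,f$.}

Let $\varepsilon\in(0,1)$, to be chosen below, and $J=\lceil\varepsilon^{-m}\rceil$. The sets
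$$
A_{j}=\{(t,x+\ell_{t}):(t,x)\in Q,\ \varepsilon^{j+1}\leq|Dv(t,x)|<\varepsilon^{j}\},\quad j=0,\dots,J-1,
$$
are disjoint. By \eqref{super} there is $j$ with $\|gI_{A_{j}}\|\leq2K\varepsilon$. Fix it and put $\lambda=\varepsilon^{j}$ and $G=g(\varepsilon+I_{A_{j}})$. Then
\begin{equation}\label{G}
\|G\|\leq4K\varepsilon,\qquad \big(\tilde g|Dv|I_{|Dv|<\lambda}\big)(t,x)\leq\lambda G(t,x+\ell_{t})\quad\text{in }Q.
\end{equation}

Choose a Borel $\bS_{\delta}$-valued $\hat a$ with $\cP(v)=\hat a^{ij}D_{ij}v$ in $Q$, and let
$$
\hat b=-2(\tilde g+M)\frac{Dv}{|Dv|}I_{|Dv|\geq\lambda}\quad\text{in }Q,\qquad\hat b=0\quad\text{outside }Q.
$$
Where $|Dv|\geq\lambda$ we have
$$
\tilde g|Dv|+M(|Dv|-1)_{+}+\hat b^{i}D_{i}v\leq-\tfrac12|\hat b|\,|Dv|\leq-\tfrac12\lambda|\hat b| .
$$
Where $|Dv|<\lambda$ the left-hand side equals $\tilde g|Dv|$, because $\lambda\leq1$. Hence, almost everywhere in $Q$,
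\begin{equation}\label{ineq}
\partial_{t}v+\hat a^{ij}D_{ij}v+\hat b^{i}D_{i}v\leq-f-\tfrac12\lambda|\hat b|+\lambda G(t,x+\ell_{t}).
\end{equation}

Let $y_{t}$ be a weak solution of the It\^o equation with coefficients $\sqrt{2\hat a},\hat b$ starting from $x_{0}$. Let $\gamma$ be the first exit time of $(t,y_{t})$ from $Q$, and put
$$
\bar f=E\int_{0}^{\gamma}f(t,y_{t})\,dt,\qquad\bar b=E\int_{0}^{\gamma}|\hat b(t,y_{t})|\,dt<\infty .
$$
We use It\^o's formula and \eqref{ineq}, and then Theorem \ref{alek} for $y_{t}+\ell_{t}$ together with \eqref{G}. This gives
$$
\bar f+\tfrac12\lambda\bar b\leq v(0,x_{0})+\lambda E\int_{0}^{\gamma}G(t,y_{t}+\ell_{t})\,dt
\leq v(0,x_{0})+\lambda N_{1}\varepsilon(1+\bar b),
$$
where $N_{1}=N_{1}(K)$. So, if $v(0,x_{0})$ were much smaller than $\lambda$, both $\bar f$ and $\bar b$ would be small. However, $\bar f+\bar b\geq c_{1}=c_{1}(K,\xi)$ by Lemma \ref{moder}. Choose $\varepsilon$ so that $N_{1}\varepsilon\leq c_{1}/8$. Then
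$$
v(0,x_{0})\geq\tfrac14\lambda(\bar f+\bar b)-\tfrac18\lambda c_{1}\geq\tfrac18\varepsilon^{J}c_{1},
$$
which is \eqref{vlow}.

{\em Step 2.} Let $x^{M}_{t}$ be the process with the same starting point and stochastic integral as $x_{t}$ and with drift $b^{M}_{t}=b_{t}I_{t<\tau,\,|b_{t}|\leq M}$. Let $\tau^{M}$ be the first exit time of $(t,x^{M}_{t})$ from $Q$. Observe that
$$
|b^{M}_{t}|\,|Dv|\leq\tilde g|Dv|+M(|Dv|-1)_{+}+(|b^{M}_{t}|-\tilde g)_{+} .
$$
Therefore \eqref{bellman}, \eqref{vlow}, and It\^o's formula imply that
$$
c_{0}\leq E\int_{0}^{\tau^{M}}\Big[f(t,x^{M}_{t})+\big(|b_{t}|I_{t<\tau}-\tilde g(t,x^{M}_{t})\big)_{+}\Big]dt .
$$
As $M\to\infty$, we have $x^{M}_{t}\to x_{t}$ uniformly on $[0,\tau]$. In particular, almost surely $\tau^{M}\leq\tau$ for all large $M$. The integrals are dominated by $K+\int_{0}^{\tau}|b_{t}|\,dt$, which is integrable by Lemma \ref{boot}. Since $f$ and $g$ are continuous, Fatou's lemma yields
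$$
c_{0}\leq E\int_{0}^{\tau}\big[f(t,x_{t})+|h-g|(t,x_{t}+\ell_{t})\big]dt .
$$
Now let $g\to h$ and $f\to I_{\Gamma}$ in $L_{p,q}$. By Lemma \ref{boot} we arrive at \eqref{occupest}. \qed

\medskip
We return to the diffusion process. In the corollaries $K\geq1$ and $r>0$.

\begin{corollary}\label{hit}
Let $0<T\leq Kr^{2}$, $U=[t,t+T)\times B_{3r}(y)$, and $\|bI_{U}\|^{q}\leq Kr$. Let $\Gamma\subset[t,t+T)\times B_{r}(y)$ be compact with $|\Gamma|\geq\xi r^{d+2}$, and let $|x-y|\leq r$. Then with $P_{t,x}$-probability at least $c(K,\xi)$ the process $(t+s,x_{s})$ hits $\Gamma$ before leaving $U$.
\end{corollary}

Indeed, scale to $r=1$, switch the drift off after time $T$, and use Theorem \ref{occup} with $\ell=0$. The time spent in $\Gamma$ is at most $K$ and is zero unless $\Gamma$ is hit.

In the next corollary it is essential that the constant in the exponent does not depend on $K$.

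\begin{corollary}\label{tube}
Let $0<T\leq Kr^{2}$, $|y-x|\leq Kr$,
$$
U=\{(t+s,x'):0\leq s\leq T,\ |x'-x-(s/T)(y-x)|<r\},
$$
and $\|bI_{U}\|^{q}\leq Kr$. Then
$$
P_{t,x}\big((t+s,x_{s})\in U\text{ for all }s\leq T\big)\geq c(K)\exp\Big(-\frac{|y-x|^{2}}{2\delta T}\Big).
$$
\end{corollary}

Proof. We may suppose that $(t,x)=(0,0)$ and $r=3$. Call the event in question $A$. Set $\ell_{s}=(s\wedge T)y/T$, $\vartheta_{s}=(2a(s,x_{s}))^{-1/2}y/T$, and
$$
Z=\exp\Big(\int_{0}^{T}\vartheta_{s}\,dw_{s}-\frac12\int_{0}^{T}|\vartheta_{s}|^{2}\,ds\Big),\qquad d\tilde P=Z\,dP_{0,0}.
$$
By Girsanov's theorem, $x_{s}-\ell_{s}$ is an It\^o process under $\tilde P$ with drift $b(s,x_{s})$. Switch this drift off after time $T\leq9K$. Then Theorem \ref{occup} applies with $10K$ in place of $K$, $h=|b|I_{U}$, and $\Gamma=[9K,10K)\times B_{1}$. A path that visits $\Gamma$ before leaving $B_{3}$ belongs to $A$. Hence $\tilde P(A)\geq c(K)$. It remains to note that
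$$
\tilde P(A)^{2}\leq P_{0,0}(A)E_{0,0}Z^{2}\leq P_{0,0}(A)\exp\big(|y|^{2}/(2\delta T)\big).\qed
$$

\begin{corollary}\label{stay}
Let $0\leq T\leq r^{2}$, $U=[t,t+T]\times B_{r}(x)$, and $\|bI_{U}\|^{q}\leq Kr$. Then, with $N=N(K)$,
$$
P_{t,x}\big(\max_{s\leq T}|x_{s}-x|<r\big)\geq\exp\Big(-N\big(Tr^{-2}+r^{-m/q}\|bI_{U}\|^{m}\big)\Big).
$$
\end{corollary}

Proof. Let $r=1$ and denote the probability on the left by $1-\varkappa$. Let $Y$ be the integral of $|b|$ along the path up to the exit from $U$. By Lemma \ref{boot}, the expectation of $Y$ is at most $N\|bI_{U}\|$ for every starting point in $U$. By the Markov property (Khasminskii's lemma), $E_{t,x}Y^{m}\leq m!(N\|bI_{U}\|)^{m}$.

If the path leaves $B_{1}(x)$ by time $T$, then either $Y\geq1/2$ or the stochastic integral reaches $1/2$ in norm by that time. Thus $\varkappa\leq N(T+\|bI_{U}\|^{m})$. On the other hand, $1-\varkappa\geq c$ by Corollary \ref{tube} with $y=x$. Consequently $-\ln(1-\varkappa)\leq\varkappa/(1-\varkappa)\leq\varkappa/c$. \qed

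\section{Estimates of exit times}\label{sec5}

For drifts moderated on all small scales, an estimate like \eqref{gaussest} is part of Theorem 3.8 of \cite{Kr23}, and the last step of our proof is borrowed from there. To make up for the lack of moderation we look for thin shells that carry little of the norm of $b$, a device known in the elliptic case (cf.\ \cite{Sa}). When $p>q$, fixed shells do not suffice, and we let them move outward.

\begin{theorem}\label{gauss}
Let $R,S>0$, $K\geq1$, $U=[t,t+S]\times B_{R}(x)$, and $\|bI_{U}\|^{q}\leq KR$. Let $\tau'$ be the first exit time of $x_{s}$ from $B_{R}(x)$. Then for $0<s\leq S$
\begin{equation}\label{gaussest}
P_{t,x}(\tau'\leq s)\leq Ne^{-cR^{2}/s},
\end{equation}
where $N=N(K)$ and $c=c(K)$.
\end{theorem}

Proof. We may suppose that $(t,x)=(0,0)$ and $R=1$. Take an integer $n\geq1$ and set $r=1/(4n)$. By \eqref{supertime} there are $0=s_{0}<\dots<s_{n}=S$ such that the intervals $J_{i}=[s_{i-1},s_{i}]$ satisfy
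$$
\|bI_{J_{i}\times B_{1}}\|^{q}\leq K/n=4Kr .
$$
The shells $A_{l}=\{x:(2l-1)r<|x|<(2l+1)r\}$, $1\leq l\leq2n-1$, are disjoint subsets of $B_{1}$. For $1\leq i\leq n$ and $0\leq k\leq n-1$ put
$$
\theta_{ik}=r^{-m/q}\|bI_{J_{i}\times A_{i+k}}\|^{m}.
$$
By \eqref{super}, $\sum_{k}\theta_{ik}\leq(4K)^{m/q}$ for each $i$. Hence at least $n/2$ values of $k$ satisfy
\begin{equation}\label{goodk}
\sum_{i=1}^{n}\theta_{ik}\leq2(4K)^{m/q}.
\end{equation}

For $k=0,\dots,n$, let $\tau^{k}\leq\infty$ be the first time $(s,x_{s})$ hits the closed set
$$
\bigcup_{i=1}^{n}J_{i}\times\{x:|x|\geq2(i+k)r\}.
$$
Then $0<\tau^{0}\leq\dots\leq\tau^{n}$, and $\tau^{n}\leq\tau'$ if $\tau'\leq S$. If $\tau^{k}\in(s_{i-1},s_{i}]$, then $|x_{\tau^{k}}|=2(i+k)r$.

Fix $k\leq n-1$. If $t',t''\in J_{i}$, $0\leq t''-t'\leq r^{2}$, and $|x'|\leq2(i+k)r$, then
\begin{equation}\label{attempt}
P_{t',x'}\Big(\max_{s\leq t''-t'}|x_{s}|<2(i+k)r+r\Big)\geq\exp\Big(-N\big((t''-t')r^{-2}+\theta_{ik}\big)\Big).
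\end{equation}
To see this, wait until $|x_{s}|=2(i+k)r$, if this happens at all, and apply Corollary \ref{stay} to the ball of radius $r$ around the point reached. This ball lies in $A_{i+k}$.

On the event in \eqref{attempt} the final position has norm less than $2(i+1+k)r$, so that \eqref{attempt} can be used again on $J_{i+1}$. Given $\tau^{k}<\infty$, we use it successively on the parts into which the points $s_{i}$ divide $[\tau^{k},(\tau^{k}+r^{2})\wedge S]$. If all these events occur, then $\tau^{k+1}\geq\tau^{k}+r^{2}$. By the strong Markov property, the conditional probability of this, given the past at $\tau^{k}$, is at least
$$
\exp\Big(-N\Big(1+\sum_{i}\theta_{ik}\Big)\Big).
$$

It follows that, for $k$ satisfying \eqref{goodk}, on $\{\tau^{k}<\infty\}$ the conditional expectation of $\exp(-(\tau^{k+1}-\tau^{k})/r^{2})$ is at most $e^{-2c_{1}}$, where $c_{1}=c_{1}(K)>0$. For the other $k$ it is at most one. Multiplying these bounds we obtain
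$$
E_{0,0}e^{-\tau^{n}/r^{2}}\leq e^{-c_{1}n},\qquad P_{0,0}(\tau'\leq s)\leq e^{16n^{2}s-c_{1}n}.
$$
If $s\leq c_{1}/32$, take $n=\lfloor c_{1}/(32s)\rfloor$. The last expression is then at most $e^{-c_{1}n/2}\leq Ne^{-c_{1}^{2}/(64s)}$. For larger $s$ estimate \eqref{gaussest} is trivial. \qed

\section{Harnack's inequality}\label{sec6}

As in \cite{KS}, we examine a point at which $u$, multiplied by a weight, is nearly maximal. The usual weight is a power of the distance to the boundary, and it is matched with a power lower bound for the probability of hitting a small ball. No such bound is available here. We therefore put the hitting probability itself into the weight.

\medskip
{\bf Proof of Theorem \ref{main}}. By scaling, let $R=1$. We may suppose that $u$ is bounded, since it is the increasing limit of the caloric functions $E_{t,x}(u\wedge k)(t+\tau_{C},x_{\tau_{C}})$. Fix $x^{*}\in\bar B_{1}$. We have to estimate $u(1,y)$, $|y|\leq1$, through $u(0,x^{*})$.

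{\em Step 1. The weight.} The function $\beta(t)=K^{-1}\|bI_{C}I_{[0,t]}\|^{q}$ is continuous and nondecreasing on $[0,2]$, with values in $[0,1]$. By \eqref{supertime},
\begin{equation}\label{beta}
\|bI_{C}I_{[s,t]}\|^{q}\leq K(\beta(t)-\beta(s)).
\end{equation}
Let $t_{*}$ be a point of minimum of $\beta(t)-2t$ on $[0,2]$. The minimum is at most $\beta(2)-4\leq-3$. Hence
\begin{equation}\label{tstar}
t_{*}\geq3/2,\qquad\beta(t_{*})-\beta(t)\leq2(t_{*}-t)\quad\text{for }t\leq t_{*}.
\end{equation}
For $1\leq t<t_{*}$ define
$$
\rho(t,x)=\min\Big(\frac{5+\beta(t)}{4}-|x|,\ \sqrt{t_{*}-t}\Big),
$$
and let $\mathcal D$ be the set where $\rho>0$. Then $\mathcal D\subset[1,2)\times B_{3/2}$ and $\rho\leq1$. For $r>0$ put
$$
\pi(t,r)=\inf_{|y|\leq3/2}P_{0,x^{*}}\big(\tau_{C}>t,\ |x_{t}-y|<r\big).
$$
This function is nondecreasing in $r$ and, by Corollary \ref{tube}, positive. Our weight is
$$
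\phi(t,x)=\rho^{n}(t,x)\,\pi\big(t,\eta\rho(t,x)\big)\in(0,1],\qquad(t,x)\in\mathcal D .
$$
The constants $\eta\in(0,1/8]$ and $n\geq1$, and two more constants $\theta\in(0,1/4]$ and $\xi>0$, will be chosen in this order. They will depend only on $d,\delta,p,K$.

If $|y|\leq1$, then $\rho(1,y)\geq1/4$, and by Corollary \ref{tube}
$$
\phi(1,y)\geq4^{-n}\pi(1,\eta/4)\geq c(K,\eta,n).
$$
Therefore it suffices to prove that
\begin{equation}\label{goal}
\mu:=\sup_{\mathcal D}u\phi\leq Nu(0,x^{*}).
\end{equation}
We may suppose that $\mu>0$. Take $z_{0}=(t_{0},y_{0})\in\mathcal D$ with $u(z_{0})\phi(z_{0})\geq\mu/2$, and write $u_{0}=u(z_{0})$, $\rho_{0}=\rho(z_{0})$. Then
\begin{equation}\label{compare}
u(z)\leq2u_{0}\,\phi(z_{0})/\phi(z),\qquad z\in\mathcal D .
\end{equation}
Let $T>0$ be the largest number such that
\begin{equation}\label{T}
T\leq\theta\rho_{0}^{2},\qquad\beta(t_{0}+T)-\beta(t_{0})\leq8\rho_{0},
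\end{equation}
and set $C'=[t_{0},t_{0}+T)\times B_{\rho_{0}/2}(y_{0})$. Since $\beta$ is nondecreasing, $\bar C'\subset\mathcal D$ and $\rho\geq\rho_{0}/2$ on $\bar C'$. By \eqref{beta},
\begin{equation}\label{local}
\|bI_{C}I_{[t_{0},t_{0}+T]}\|^{q}\leq8K\rho_{0}.
\end{equation}

{\em Step 2. The lateral boundary of $C'$.} Let $\tau'$ be the first exit time of $x_{s}$ from $B_{\rho_{0}/2}(y_{0})$. By Theorem \ref{gauss} and \eqref{local},
\begin{equation}\label{tail}
P_{z_{0}}(\tau'\leq s)\leq N_{1}e^{-\nu\rho_{0}^{2}/s},\qquad0<s\leq T,
\end{equation}
with $N_{1}=N_{1}(K)$ and $\nu=\nu(K)>0$. Choose $\eta$ so that $\eta^{2}\leq\delta\nu$, and put $r=\eta\rho_{0}$. We claim that for $0<s\leq T$
\begin{equation}\label{pi}
\pi(t_{0}+s,r/2)\geq c_{1}e^{-\nu\rho_{0}^{2}/(2s)}\pi(t_{0},r),\qquad
\pi(t_{0}+s,2r)\geq c_{1}\pi(t_{0},r),
\end{equation}
where $c_{1}=c_{1}(K,\eta)$ does not depend on $n$ or $\theta$.

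Indeed, let $|y|\leq3/2$ and suppose that at time $t_{0}$ the process is at $x'\in B_{r}(y)$. For the first inequality apply Corollary \ref{tube} to the tube of radius $r/2$ and duration $s$ leading from $x'$ to $y$, and note that $r^{2}/(2\delta s)\leq\nu\rho_{0}^{2}/(2s)$. For the second one use the tube of radius $r$ leading from $x'$ to $x'$. Both tubes lie in $C$. By \eqref{T} and \eqref{local}, the hypotheses of the corollary hold with $16K\eta^{-2}$ in place of $K$. The Markov property now gives \eqref{pi}.

Choose $n$ so that $2^{n}c_{1}\geq16$. From \eqref{compare} and the first inequality in \eqref{pi} we get
\begin{equation}\label{ubound}
u(t_{0}+s,x)\leq N_{2}u_{0}e^{\nu\rho_{0}^{2}/(2s)}\quad\text{for }(t_{0}+s,x)\in\bar C',\ s>0,
\end{equation}
where $N_{2}=2^{n+1}/c_{1}$. Integrating this against \eqref{tail} and using $\rho_{0}^{2}/T\geq1/\theta$, we find that
\begin{equation}\label{lateral}
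E_{z_{0}}u(t_{0}+\tau',x_{\tau'})I_{\tau'\leq T}\leq2N_{1}N_{2}e^{-\nu/(2\theta)}u_{0}\leq u_{0}/8,
\end{equation}
where the last inequality is our choice of $\theta$.

{\em Step 3. We have $T=\theta\rho_{0}^{2}$.} Suppose not. Then $\beta(t_{0}+T)-\beta(t_{0})=8\rho_{0}$, and in particular $\rho_{0}\leq1/8$. During the time $T$ the lateral boundary of $\mathcal D$ moves outward by $2\rho_{0}$. Furthermore, \eqref{tstar} gives $t_{*}-t_{0}\geq4\rho_{0}$, whence
$$
t_{*}-t_{0}-T\geq4\rho_{0}-\rho_{0}^{2}\geq4\rho_{0}^{2}.
$$
Thus $\rho\geq2\rho_{0}$ on the top of $C'$. By the second inequality in \eqref{pi}, on the top we have $\phi\geq2^{n}c_{1}\phi(z_{0})\geq16\phi(z_{0})$, and so $u\leq u_{0}/8$ there. Together with \eqref{lateral} this yields
$$
u_{0}=E_{z_{0}}u(t_{0}+\tau'\wedge T,x_{\tau'\wedge T})\leq u_{0}/4,
$$
which is impossible since $u_{0}>0$.

{\em Step 4. The set $\Gamma=\{z\in C':u(z)>u_{0}/4\}$ satisfies $|\Gamma|\geq\xi\rho_{0}^{d+2}$.} Suppose not. Then there is a compact $F\subset C'\setminus\Gamma$ with $|C'\setminus F|<\xi\rho_{0}^{d+2}$. Let $\gamma$ be the first time $(t_{0}+s,x_{s})$ hits $F$. By \eqref{local}, scaling, and Lemma \ref{boot},
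$$
TP_{z_{0}}(\gamma\wedge\tau'>T)\leq E_{z_{0}}\int_{0}^{\tau'\wedge T}I_{C'\setminus F}(t_{0}+s,x_{s})\,ds\leq N_{3}\rho_{0}^{2}\xi^{1/(d+1)},
$$
where $N_{3}=N_{3}(K)$. Apply \eqref{caloric} with the stopping time $\gamma\wedge\tau'\wedge T$. Using Step 3, \eqref{ubound}, and \eqref{lateral}, we obtain
$$
u_{0}\leq u_{0}/4+u_{0}/8+N_{2}N_{3}\theta^{-1}e^{\nu/(2\theta)}\xi^{1/(d+1)}u_{0}.
$$
We choose $\xi$ so that the last term is at most $u_{0}/8$, and reach a contradiction.

{\em Step 5. Conclusion.} Take a compact $\Gamma'\subset\Gamma$ with $|\Gamma'|\geq|\Gamma|/2$. Since $|y_{0}|+\rho_{0}\leq3/2$ and $\rho_{0}\leq1$, the cylinder $[t_{0},t_{0}+T)\times B_{3\rho_{0}/2}(y_{0})$ lies in $C$. In view of \eqref{local} and Step 4, Corollary \ref{hit} applies to $\Gamma'$ with $\rho_{0}/2$ in place of $r$. Since $u\geq0$, it shows along with \eqref{caloric} that $u(t_{0},x)\geq cu_{0}$ for $|x-y_{0}|\leq\rho_{0}/2$. One more application of \eqref{caloric}, with the stopping time $t_{0}\wedge\tau_{C}$, gives
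$$
u(0,x^{*})\geq cu_{0}\,\pi(t_{0},\eta\rho_{0})\geq cu_{0}\,\phi(z_{0})\geq c\mu/2 .
$$
This is \eqref{goal}. \qed

\medskip
{\bf Proof of Theorem \ref{pde}}. Since $u$ is continuous, we may shrink and shift $C$ slightly and suppose that the assumptions on $u$ hold in a neighborhood of $\bar C$. The equation shows that $b^{i}D_{i}u\in L_{p,q}(C)$. Set $b_{(k)}=bI_{C}I_{|b|\leq k}$. Then in $C$
$$
\partial_{t}u+a^{ij}D_{ij}u+b^{i}_{(k)}D_{i}u=f_{k}:=f-I_{|b|>k}\,b^{i}D_{i}u,
$$
and $f_{k}\to f$ in $L_{p,q}(C)$ by dominated convergence.

Take a diffusion process corresponding to $a,b_{(k)}$ and use it to define
$$
u_{k}(t,x)=E_{t,x}u(t+\tau_{C},x_{\tau_{C}}).
$$
This function is nonnegative and caloric, so it satisfies \eqref{harnack} with $N$ independent of $k$. For processes with bounded drift, It\^o's formula holds for continuous functions of class $W^{1,2}_{p,q}$ (Theorem 5.13 of \cite{Kr23}). Combined with Lemma \ref{boot} and scaling, it gives
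$$
|u-u_{k}|\leq N(K)R^{d/p}\|f_{k}I_{C}\|\quad\text{in }C.
$$
Letting $k\to\infty$ finishes the proof. \qed

\end{document}
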